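\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\HN}{\mathrm{HN}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calO}{\mathcal{O}}

\title{About the sharpness of holomorphic Morse inequalities\\ and the regularity of Harder-Narasimhan potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.}
On an arbitrary compact complex manifold, we prove Demailly's conjecture on the sharpness of holomorphic Morse inequalities for every line bundle admitting a metric whose curvature has at most one non-positive eigenvalue. We deduce the conjecture for all compact complex surfaces, for big $1$-ample line bundles and movable line bundles on projective threefolds, and for tautological bundles of vector bundles with positive slopes over surfaces. The same argument computes the Wess-Zumino-Witten functional of any relatively K\"ahler class over a curve.

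We also show that Harder-Narasimhan potentials are Lipschitz along the fibers, although the filtration defining them need not be finitely generated.

\tableofcontents

\section{Introduction}

Let $F$ be a holomorphic line bundle over a compact connected complex manifold $Y$ of dimension $n$. For a smooth closed real $(1,1)$-form $\alpha$, let $Y(\alpha,q)$ be the open set where $\alpha$ has $q$ negative and $n-q$ positive eigenvalues. The \emph{asymptotic cohomology} and the \emph{Morse integrals} are
\begin{equation}
\hat h^q(Y,F):=\limsup_{k\to\infty}\frac{n!}{k^n}\dim H^q(Y,F^{\otimes k}),
\qquad
M_q(\alpha):=\int_{Y(\alpha,q)}(-1)^q\alpha^n .
\end{equation}
Demailly \cite{Dem85} proved that $\hat h^q(Y,F)\le M_q(\alpha)$ for any $\alpha$ in the Bott-Chern class $c_1(F)$. He later asked whether this bound is optimal.

\medskip
\noindent\textbf{Conjecture 1.} (Demailly \cite{Dem10}) We have $\hat h^q(Y,F)=\inf_{\alpha\in c_1(F)}M_q(\alpha)$.
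\medskip

Demailly \cite{Dem11} proved this on projective manifolds when $q=0$ or $n\le2$. Finski \cite[Corollary 1.5]{Fin} proved it for relatively ample line bundles on submersions over a curve. His metrics are approximate solutions of an equation of Wess-Zumino-Witten type, whose right-hand side is a bounded function called the Harder-Narasimhan potential. They are built from direct images, so the construction depends on the fibration. This leaves two questions, both raised in \cite{Fin}.

\medskip
\noindent A) Can one construct optimal metrics when there is no fibration over a curve?

\smallskip
\noindent B) How regular is the Harder-Narasimhan potential, and does it come from a finitely generated filtration?
\medskip

We begin with Question A). Fix a Hermitian form $\omega$ on $Y$, and let $\kappa_1(\alpha)\le\dots\le\kappa_n(\alpha)$ be the eigenvalues of $\alpha$ with respect to $\omega$. Recall that a class is \emph{$1$-positive} if it contains a smooth form $\theta$ with $\kappa_2(\theta)>0$ everywhere. This is the hypothesis under which the Andreotti-Grauert theorem \cite{AG} gives vanishing in degrees $q\ge2$. When $\omega$ is K\"ahler, we call a class \emph{almost $1$-positive} if there is $C>0$ such that, for any $\epsilon>0$, the class contains a smooth form $\theta$ with $\kappa_1(\theta)\ge-C$ and $\kappa_2(\theta)\ge-\epsilon$. We apply both terms to line bundles through their first Chern class. Our main result is the following.

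\begin{thm}\label{thm_main}
Assume that $F$ or $F^*$ is $1$-positive, or that $Y$ is K\"ahler and $F$ or $F^*$ is almost $1$-positive. Then for any $\epsilon>0$, there is a smooth form $\alpha\in c_1(F)$ such that
\begin{equation}\label{eq_main}
M_q(\alpha)\le\hat h^q(Y,F)+\epsilon\qquad\text{for all }q=0,\dots,n.
\end{equation}
In particular, Conjecture 1 holds for $F$ in every degree.
\end{thm}

\begin{rem}
a) One form serves all the degrees. Hence $\inf_\alpha\int_Y|\alpha^n|=\sum_q\hat h^q(Y,F)$, which is \cite[Conjecture 2]{Fin} for these line bundles.

b) We do not settle Conjecture 1 in general. If neither $F$ nor $F^*$ is (almost) $1$-positive, our method gives nothing in degrees $0<q<n$. This already happens on projective threefolds.
\end{rem}

For big line bundles on threefolds, the hypothesis follows from cohomological vanishing alone. Recall that $F$ is \emph{$1$-ample} if, for any coherent sheaf $\mathcal G$, we have $H^q(Y,\mathcal G\otimes F^{\otimes k})=0$ for $q\ge2$ and $k$ large.

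\begin{cor}\label{cor_three}
A big $1$-ample line bundle on a projective threefold is $1$-positive, and it satisfies the conclusion of Theorem \ref{thm_main}.
\end{cor}

Such a passage from vanishing to curvature is not automatic, as the examples of Du-Xie \cite{DX} and Liu-Wan \cite{LW} show for ample vector bundles of rank two over surfaces. We list some further cases.

\begin{cor}\label{cor_list}
The conclusion of Theorem \ref{thm_main} holds in each of the following situations.

a) $Y$ is a compact complex surface and $F$ is arbitrary.

b) $F$ is relatively ample for a surjective holomorphic map from $Y$ to a compact Riemann surface. The fibers may be singular.

c) $Y$ is K\"ahler, $F$ is pseudoeffective, and its non-nef locus contains no analytic subset of dimension $\ge2$. This includes all movable line bundles on K\"ahler threefolds.

d) $Y$ is a submanifold of $\mathbb P(E^*)$, where $E$ is a vector bundle over a compact K\"ahler surface whose Harder-Narasimhan slopes are all positive, and a positive power of $F$ is $\calO(1)|_Y$.
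\end{cor}

\begin{rem}
Parts a) and b) contain \cite[Theorem 1.5]{Dem11} and \cite[Corollary 1.5]{Fin} respectively. Part d) applies to fibrations over surfaces, by taking for $E$ a direct image of a relatively very ample power of $F$. It also applies to the cotangent bundle of a surface with ample canonical bundle, where $\hat h^0$ measures the growth of symmetric differentials.
\end{rem}

All of this rests on one statement about arbitrary Bott-Chern classes. Following Boucksom \cite{Bou02}, we set
\begin{equation}
\vol([\theta]):=\sup_T\int_YT_{ac}^n ,
\end{equation}
where $T$ runs over the closed positive currents in $[\theta]$ and $T_{ac}$ is the absolutely continuous part of $T$. The volume is zero if there is no such current.

\begin{thm}\label{thm_key}
Let $\theta$ be a smooth closed real $(1,1)$-form on $Y$. Let $\gamma\ge0$ be a smooth $(1,1)$-form, not necessarily closed, such that $\theta+\gamma>0$. Then for any $\epsilon>0$, there is a smooth form $\alpha\in[\theta]$ with
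\begin{equation}
\alpha+\gamma>0,\qquad M_0(\alpha)\le\vol([\theta])+\epsilon .
\end{equation}
\end{thm}

In other words, $M_0$ can be made optimal without creating negative directions beyond those allowed by $\gamma$. If $\gamma$ has rank at most one, then $M_0$ and $M_1$ are the only non-zero Morse integrals, and their difference is topological.

For instance, let $\pi:Y\to B$ be a surjective holomorphic map onto a compact Riemann surface with a K\"ahler form $\omega_B$. We call $\alpha$ \emph{relatively K\"ahler} if $\alpha+c\,\pi^*\omega_B>0$ for some $c>0$. The Wess-Zumino-Witten equation is then $\alpha^n=0$, and the associated functional is $\int_Y|\alpha^n|$.

\begin{cor}\label{cor_wzw}
For any class $[\theta]$ containing a relatively K\"ahler form, we have
\begin{equation}\label{eq_wzw}
\inf\int_Y|\alpha^n|=2\vol([\theta])-\int_Y\theta^n ,
\end{equation}
whether the infimum is taken over all smooth $\alpha\in[\theta]$ or only over the relatively K\"ahler ones. In particular, the infimum vanishes if and only if $\int_Y\theta^n=0$ and $[\theta]$ is not big.
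\end{cor}

Combined with Chen's volume formula \cite{ChenVol}, this recovers \cite[Theorem 1.1]{Fin} over a curve, and it extends that result to transcendental classes and singular fibers.

We turn to Question B). Let $\pi:X\to B$ be a holomorphic submersion with connected fibers between compact K\"ahler manifolds, with $B$ of any dimension. Let $L$ be a line bundle on $X$ with a relatively positive metric $h^L$ of curvature $\omega_L$. The Harder-Narasimhan filtrations of the sheaves $E_k:=\pi_*L^{\otimes k}$ induce a filtration on the section ring of almost every fiber $X_b$. The \emph{Harder-Narasimhan potential} $\HN(\omega_L)\in L^\infty(X)$ is the limit of the normalized fiberwise Bergman kernels weighted by this filtration, see \cite[\S2]{Fin}. Finski observed that finite generation of the filtration would imply Lipschitz regularity, by \cite{CTW}. We show that the regularity holds along the fibers, while finite generation can fail.

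\begin{thm}\label{thm_hn}
a) There is $C>0$ such that, for almost every $b\in B$, the restriction of $\HN(\omega_L)$ to $X_b$ coincides almost everywhere with a function which is $C$-Lipschitz for the metric $\omega_L|_{X_b}$.

b) There are a submersion from a projective threefold to an elliptic curve and a relatively ample line bundle for which the filtration is not finitely generated on any fiber.
\end{thm}

Let us describe the proofs and their relation to earlier work. For Theorem \ref{thm_key}, we solve a sequence of Monge-Amp\`ere equations with background forms $\theta+\beta_j\gamma$. Each solution tells us how much the function $\beta_j$ can be lowered at the next step, and the solutions decrease. The use of an exponential right-hand side to produce monotone limits is close to Berman \cite{Ber}, and the way we pass to the limit follows Boucksom \cite{Bou02}. Unlike \cite{Dem11} and \cite{Fin}, we use neither Zariski decompositions nor direct images in this construction. The $1$-positive metrics in the corollaries are obtained by gluing along base loci, as in Demailly \cite{Dem11} and Matsumura \cite{Mat}.

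For Theorem \ref{thm_hn}, the point is that differentiating a section lowers its weight by at most a fixed constant. This is an analogue of the differentiation lemma of Ein-K\"uchle-Lazarsfeld \cite{EKL}. The example in part b) uses projective bundles over abelian surfaces, in the manner of Cutkosky \cite{Cut}.

Theorem \ref{thm_key} is proved in Section \ref{sect_ma}. In Section \ref{sect_morse} we deduce Theorem \ref{thm_main} and Corollary \ref{cor_wzw}, and in Section \ref{sect_pos} we deduce Corollaries \ref{cor_three} and \ref{cor_list}. Sections \ref{sect_lip} and \ref{sect_fg} treat the two parts of Theorem \ref{thm_hn}.

\textbf{Notations}. We write $dd^c:=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and $\theta_f:=\theta+dd^cf$. For $g>0$, we denote by $\tr_g\gamma$ the sum of the eigenvalues of $\gamma$ with respect to $g$. If $n=1$, we put $\kappa_2:=+\infty$. We denote by $\widetilde{\max}$ a regularized maximum, equal to the maximum when its two arguments differ by at least $1$. At every point, it satisfies
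\begin{equation}\label{eq_max}
\theta_{\widetilde{\max}(f,g)}\ge s\,\theta_f+(1-s)\,\theta_g\qquad\text{for some }s\in[0,1].
\end{equation}

\section{A monotone sequence of Monge-Amp\`ere equations}\label{sect_ma}

The purpose of this section is to prove Theorem \ref{thm_key}. We use the following form of the Aubin-Yau theorem on Hermitian manifolds.

\begin{thm}[Cherrier \cite{Che}]\label{thm_che}
Let $\chi$ be a smooth real $(1,1)$-form on $Y$, not necessarily closed, such that $\chi+dd^c\psi>0$ for some smooth function $\psi$. Then there is a smooth function $\varphi$ with $\chi+dd^c\varphi>0$ and $(\chi+dd^c\varphi)^n=e^\varphi\omega^n$.
\end{thm}

We construct by induction smooth functions $\beta_j:Y\to\,]0,1]$ and $\varphi_j:Y\to\mathbb R$ such that
\begin{equation}\label{eq_ma}
g_j:=\theta+\beta_j\gamma+dd^c\varphi_j>0,\qquad g_j^n=e^{\varphi_j}\omega^n .
\end{equation}
We start from $\beta_0:=1$, for which Theorem \ref{thm_che} provides $\varphi_0$. Given $\beta_j$ and $\varphi_j$, we put
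\begin{equation}\label{eq_beta}
\tau_j:=\tr_{g_j}\gamma,\qquad \beta_{j+1}:=\beta_j\Big(1-\frac1{2(1+\tau_j)}\Big).
\end{equation}
Since $0\le\gamma\le\tau_jg_j$ and $\beta_j\le1$, we have $0\le(\beta_j-\beta_{j+1})\gamma\le g_j/2$. Therefore
\begin{equation}\label{eq_step}
\tfrac12g_j\le\theta+\beta_{j+1}\gamma+dd^c\varphi_j\le g_j .
\end{equation}
By the left inequality, Theorem \ref{thm_che} applies to $\theta+\beta_{j+1}\gamma$ and provides $\varphi_{j+1}$.

\begin{lem}\label{lem_limit}
The sequence $\varphi_j$ decreases. If its limit $\varphi$ is not identically $-\infty$, then $T:=\theta+dd^c\varphi$ is a closed positive current, and $T_{ac}^n\ge e^\varphi\omega^n$ almost everywhere.
\end{lem}

\begin{proof}
At a maximum point of $\varphi_{j+1}-\varphi_j$, the right inequality in \eqref{eq_step} gives $0<g_{j+1}\le g_j$. By \eqref{eq_ma}, we get $\varphi_{j+1}\le\varphi_j$ at this point, and hence everywhere.

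Assume that $\varphi\not\equiv-\infty$. As $dd^c\varphi_j\ge-\theta-\gamma$ for all $j$, the function $\varphi$ is quasi-plurisubharmonic, and $\varphi_j\to\varphi$ in $L^1$. In particular, the integrals
\[
\int_Yg_j\wedge\omega^{n-1}=\int_Y(\theta+\beta_j\gamma)\wedge\omega^{n-1}+\int_Y\varphi_j\,dd^c(\omega^{n-1})
\]
are bounded. By Fatou's lemma, $\liminf_j\tr_\omega g_j<\infty$ almost everywhere.

The product of the eigenvalues of $g_j$ is $e^{\varphi_j}\ge e^\varphi$, so each eigenvalue is at least $e^\varphi(\tr_\omega g_j)^{1-n}$. It follows that
\[
\tau_j\le\tr_\omega\gamma\cdot(\tr_\omega g_j)^{n-1}e^{-\varphi},
\]
and so $\liminf_j\tau_j<\infty$ almost everywhere. At any such point, infinitely many of the factors in \eqref{eq_beta} stay below a constant smaller than $1$. Thus $\beta_j\to0$ almost everywhere, and in $L^1$ by dominated convergence. We conclude that $g_j\to T$ weakly, and hence that $T\ge0$.

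For the last claim, we identify forms with Hermitian matrices in a chart. For a semipositive matrix $A$, we have
\begin{equation}\label{eq_det}
n(\det A)^{1/n}=\inf_H\tr(HA),
\end{equation}
where $H$ runs over a countable dense set of positive matrices of determinant $1$. For each such $H$, we get $\tr(Hg_j)\ge n(e^\varphi\det\omega)^{1/n}$. In the limit, the measure $\tr(HT)$ dominates the same density, and so does its absolutely continuous part $\tr(HT_{ac})$. Applying \eqref{eq_det} to $T_{ac}$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_key}]
Let $\alpha_j:=\theta+dd^c\varphi_j=g_j-\beta_j\gamma$. Then $\alpha_j+\gamma\ge g_j>0$. On $Y(\alpha_j,0)$ we have $0<\alpha_j\le g_j$, so
\[
M_0(\alpha_j)\le\int_Yg_j^n=\int_Ye^{\varphi_j}\omega^n .
\]
The right-hand side decreases to $\int_Ye^\varphi\omega^n$. This is zero if $\varphi\equiv-\infty$. Otherwise, it is at most $\int_YT_{ac}^n\le\vol([\theta])$ by Lemma \ref{lem_limit}. We take $\alpha:=\alpha_j$ with $j$ large.
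\end{proof}

\section{Morse integrals of $1$-positive classes}\label{sect_morse}

In this section we deduce Theorem \ref{thm_main} and Corollary \ref{cor_wzw} from Theorem \ref{thm_key}. We need three known facts about the volume.

First, on any compact complex manifold,
\begin{equation}\label{eq_vol}
\vol(c_1(F))=\hat h^0(Y,F).
\end{equation}
This is due to Boucksom \cite{Bou02} in the K\"ahler case and to Popovici \cite[Theorem 1.3]{Pop} in general. Second, if $Y$ is K\"ahler, the volume is continuous on $H^{1,1}(Y,\mathbb R)$, and it is positive exactly on big classes \cite{Bou02}. Third, if $Y$ is K\"ahler, then for any smooth closed form $\alpha$,
\begin{equation}\label{eq_low}
\vol([\alpha])\le M_0(\alpha).
\end{equation}
Indeed, for a big class, the volume equals the integral of $\alpha^n$ over the set where the largest non-positive $\alpha$-plurisubharmonic function vanishes \cite{DNT}, and $\alpha\ge0$ on this set.

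\begin{lem}\label{lem_rank}
Let $\theta$ be a smooth real $(1,1)$-form with $\kappa_1(\theta)\ge-C$ and $\kappa_2(\theta)>0$, where $C>0$. Then there is a smooth form $\gamma$, of rank at most one at every point, with $0\le\gamma\le(C+1)\omega$ and $\theta+\gamma>0$.
\end{lem}

\begin{proof}
Choose $c>0$ with $\kappa_2(\theta)\ge c$. Let $f:\mathbb R\to[0,C+1]$ be a smooth compactly supported function, equal to $C+1$ on $[-C,0]$ and to $0$ on $[c,+\infty[$. Using $\omega$, we view $\theta$ as a Hermitian endomorphism, and we put $\gamma:=f(\theta)$. This form is smooth, as one sees by writing $f$ as a Fourier integral. Its eigenvalues are $f(\kappa_i(\theta))$, and they vanish for $i\ge2$. Finally, $\theta+\gamma>0$ because $x+f(x)>0$ for $x\ge-C$.
\end{proof}

\begin{prop}\label{prop_class}
Let $[\theta]$ be a $1$-positive class, or an almost $1$-positive class on a K\"ahler manifold. Then for any $\epsilon>0$, there is a smooth form $\alpha\in[\theta]$ with $M_0(\alpha)\le\vol([\theta])+\epsilon$ and $M_q(\alpha)\le\epsilon$ for $q\ge2$.
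\end{prop}

\begin{proof}
In the first case, we apply Theorem \ref{thm_key} with $\gamma$ from Lemma \ref{lem_rank}. The resulting form $\alpha$ is positive on the kernel of $\gamma$, so $Y(\alpha,q)$ is empty for $q\ge2$.

In the second case, let $0<\delta\le1$, and choose $\theta$ in the class with $\kappa_1(\theta)\ge-C$ and $\kappa_2(\theta)\ge-\delta$. The first case, applied to $\theta+2\delta\omega$, gives $\alpha'\in[\theta+2\delta\omega]$ such that
\[
\alpha'\ge-(C+1)\omega,\qquad M_0(\alpha')\le\vol([\theta+2\delta\omega])+\delta,\qquad M_q(\alpha')=0\quad\text{for }q\ge2 .
\]
We put $\alpha:=\alpha'-2\delta\omega$ and $C':=2C+4$. For $s\in[0,2\delta]$, the eigenvalues $\kappa_i$ of $\alpha'$ satisfy $|\kappa_i-s|\le\kappa_i+C'$.

At a fixed point, consider the function of $s$ which equals $|\prod_i(\kappa_i-s)|$ when exactly $q$ factors are negative, and equals zero otherwise. It is continuous and piecewise polynomial, and its derivative is bounded by $\sum_i\prod_{l\ne i}(\kappa_l+C')$. Integrating over $Y$, we obtain
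\[
|M_q(\alpha)-M_q(\alpha')|\le2n\delta\int_Y(\alpha'+C'\omega)^{n-1}\wedge\omega .
\]
The last integral is cohomological, so it stays bounded as $\delta\to0$. We conclude by the continuity of the volume.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Assume first that the hypothesis holds for $F$. By Proposition \ref{prop_class} and \eqref{eq_vol}, for any $\epsilon>0$, there is $\alpha\in c_1(F)$ with $M_0(\alpha)\le\hat h^0(Y,F)+\epsilon$ and $M_q(\alpha)\le\epsilon$ for $q\ge2$. Demailly's inequalities then give $\hat h^q(Y,F)=0$ for $q\ge2$. Hence, by the Riemann-Roch theorem,
\[
\hat h^1(Y,F)=\hat h^0(Y,F)-\int_Yc_1(F)^n .
\]
Since $\sum_q(-1)^qM_q(\alpha)=\int_Yc_1(F)^n$, we get $M_1(\alpha)\le\hat h^1(Y,F)+n\epsilon$. This proves \eqref{eq_main}.

Assume now that the hypothesis holds for $F^*$. Changing signs, we obtain $\alpha\in c_1(F)$ with $M_n(\alpha)\le\hat h^0(Y,F^*)+\epsilon$ and $M_q(\alpha)\le\epsilon$ for $q\le n-2$. We claim that $\hat h^0(Y,F^*)\le\hat h^n(Y,F)$. This is clear if the left-hand side is zero. Otherwise $Y$ is Moishezon, so twisting by $K_Y$ does not change the leading growth of $\dim H^0(Y,(F^*)^{\otimes k})$, and the claim follows from Serre duality. The degree $n-1$ is then treated by the Riemann-Roch theorem as above.
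\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_wzw}]
Note that $Y$ is K\"ahler. For any $\alpha\in[\theta]$, we have
\[
\int_Y|\alpha^n|=2\sum_{q\text{ even}}M_q(\alpha)-\int_Y\theta^n .
\]
So \eqref{eq_low} gives the lower bound in \eqref{eq_wzw}. For the upper bound, we apply Theorem \ref{thm_key} with $\gamma:=c\,\pi^*\omega_B$, which has rank at most one. The resulting form is relatively K\"ahler, and $M_q(\alpha)=0$ for $q\ge2$. The last statement follows from \eqref{eq_wzw} and the bound $|\int_Y\theta^n|\le\int_Y|\alpha^n|$.
\end{proof}

\section{Construction of $1$-positive metrics}\label{sect_pos}

We now verify the hypothesis of Theorem \ref{thm_main} in the situations of Corollaries \ref{cor_three} and \ref{cor_list}. The following lemma reduces the problem to a base locus, cf. \cite{Mat}. We write $T_xZ$ for the Zariski tangent space of a reduced analytic set $Z$.

\begin{lem}\label{lem_glue}
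Let $Z\subsetneq Y$ be an analytic subset, and let $\delta\in\mathbb R$, $C>0$. Assume the following.

i) There is a smooth function $\varphi$ on $Y\setminus Z$, tending to $-\infty$ along $Z$, with $\theta_\varphi\ge\delta\omega$.

ii) There is a smooth function $f$ on $Y$ such that, at every $x\in Z$, we have $\kappa_1(\theta_f)>-C$, and $\theta_f$ is positive on a subspace of $T_xZ$ of codimension at most one.

Then there is a smooth form $\alpha\in[\theta]$ with $\kappa_1(\alpha)\ge\min(\delta,-C)$ and $\kappa_2(\alpha)\ge\min(\delta,0)$. If $\delta>0$, then $\kappa_2(\alpha)>0$.
\end{lem}

\begin{proof}
Let $\rho$ be obtained by gluing, with a partition of unity, the sums of squared moduli of local generators of the ideal of $Z$. At $x\in Z$, the form $dd^c\rho$ is semipositive, with kernel $T_xZ$.

Let $H_0\subset T_xZ$ be the subspace from ii). For $M$ large, $\theta_{f+M\rho}$ is positive on $H_0\oplus(T_xZ)^\perp$, so $\kappa_2(\theta_{f+M\rho})>0$ at $x$. On $Z$, this eigenvalue is continuous in $x$ and non-decreasing in $M$. By compactness, one value of $M$ works at all points of $Z$. Hence $f':=f+M\rho$ satisfies $\kappa_1(\theta_{f'})>-C$ and $\kappa_2(\theta_{f'})>0$ on an open neighborhood $U$ of $Z$.

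Choose a constant $A$ with $\varphi+A>f'+1$ on $Y\setminus U$. The function $\psi:=\widetilde{\max}(\varphi+A,f')$ equals $f'$ near $Z$, so it is smooth on $Y$. It equals $\varphi+A$ near $Y\setminus U$. By \eqref{eq_max}, the form $\alpha:=\theta_\psi$ has the required properties.
\end{proof}

We also use the following observation, cf. \cite[Lemma 4.4]{Dem11}. Given a finite set $P\subset Y$ and $K>0$, there is a smooth function $\psi$ with
\begin{equation}\label{eq_bump}
dd^c\psi\ge-\omega\ \text{ on }Y,\qquad dd^c\psi\ge K\omega\ \text{ at the points of }P .
\end{equation}
Indeed, in disjoint charts centered at these points, take $\psi:=c\chi\log(|z|^2+\eta)$, where $\chi$ is a cutoff function. Choose first $c>0$ small, and then $\eta>0$ small.

\begin{proof}[Proof of Corollary \ref{cor_list}]
a) Take for $\omega$ a Gauduchon metric \cite{Gau}. Solving a Laplace equation, we find $\theta\in c_1(F)$ with $\theta\wedge\omega=c\,\omega^2$ for a constant $c$. If $c>0$, then $F$ is $1$-positive, and if $c<0$, then $F^*$ is. If $c=0$, then $M_0(\theta)=M_2(\theta)=0$. In this case $\hat h^0=\hat h^2=0$, and the Riemann-Roch theorem gives $\hat h^1=M_1(\theta)$.

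b) The twist of $F$ by the pull-back of a sufficiently ample line bundle is ample. So $c_1(F)$ contains the difference of a K\"ahler form and a form of rank at most one. Such a form has $\kappa_2>0$.

c) Fix $\theta\in c_1(F)$ and $C$ with $\kappa_1(\theta)>1-C$. By Demailly's regularization theorem \cite{Dem92}, see \cite[\S3]{Bou04}, for any $\epsilon>0$, there is a current $\theta_\varphi\ge-\epsilon\omega$ with analytic singularities along a set $Z$ contained in the non-nef locus. Thus $\dim Z\le1$, and $\dim T_xZ\le1$ outside a finite set $P$.

The function $f:=\psi$ from \eqref{eq_bump}, with $K$ large, satisfies condition ii) of Lemma \ref{lem_glue}. As $C$ does not depend on $\epsilon$, the lemma shows that $F$ is almost $1$-positive. Finally, the non-nef locus of a movable class contains no divisor \cite{Bou04}, which gives the statement on threefolds.

d) Let $(B,\omega_B)$ be the base surface. For a metric $h$ on $E$ with curvature $R^h$, put $K_h:=\frac{\sqrt{-1}}{2\pi}R^h\wedge\omega_B/\omega_B^2$. By Daskalopoulos-Wentworth \cite[Theorem 3.11]{DW}, we can choose $h$ so that $K_h$ is arbitrarily $L^1$-close to a Hermitian endomorphism whose eigenvalues are the suitably normalized Harder-Narasimhan slopes of $E$. We may therefore assume that the smallest eigenvalue of $K_h$ has positive mean.

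Choose a smooth function $v$ below this eigenvalue, with mean $c>0$, and solve $dd^cf\wedge\omega_B=(c-v)\,\omega_B^2$. The metric $he^{-f}$ then satisfies $K_{he^{-f}}\ge c$; the existence of such metrics was shown in \cite{LZZ}.

The curvature of the induced metric on $\calO(1)$ is the direct sum of the Fubini-Study form along the fibers and a horizontal form of positive trace. Since $\dim B=2$, this curvature is positive on a hyperplane at each point. The same property holds for its restriction to $Y$, so $F$ is $1$-positive.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_three}]
Fix $\theta\in c_1(F)$. By Kodaira's lemma, a multiple of $F$ is the sum of an ample divisor and an effective divisor. Let $Z$ be the support of the latter. Then condition i) of Lemma \ref{lem_glue} holds with $\delta>0$, and it remains to construct $f$.

Let $\Gamma$ be the singular locus of $Z$. Let $\nu:\tilde Z\to Z$ be a projective resolution which is an isomorphism over $Z\setminus\Gamma$, and for which the ideal of $\Gamma$ pulls back to the ideal of a divisor $\Delta$ with normal crossing support.

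The sheaves $R^1\nu_*\mathcal G$ have finite support and $R^2\nu_*\mathcal G=0$. So the Leray spectral sequence shows that $\nu^*F$ is $1$-ample. By \cite[Theorem 9.1]{Tot}, its dual is not pseudoeffective on any component of $\tilde Z$. Hence there is a K\"ahler form $\tilde\omega$ on $\tilde Z$ for which $\nu^*F$ has positive degree on each component. Solving a Laplace equation, we find a smooth function $f_0$ on $\tilde Z$ with $\tr_{\tilde\omega}(\nu^*\theta+dd^cf_0)>0$. If $\Gamma$ is empty, any smooth extension of $f_0$ satisfies ii). We now assume that $\Gamma\neq\emptyset$.

Let $\rho:=\sum|s_i|^2$, where the $s_i$ generate the twist of the ideal of $\Gamma$ by an ample Hermitian line bundle. Then $dd^c\log(\rho+\eta)\ge-C\omega$ for all $\eta\ge0$. For $c>0$ small, the function $f_1:=f_0+c\log\rho$ on $Z\setminus\Gamma$ still satisfies $\tr_{\tilde\omega}\theta_{f_1}>0$, and it tends to $-\infty$ along $\Gamma$. We will glue it with a function defined near $\Gamma$.

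Let $r$ be the distance to $\Delta$ in $\tilde Z$. Near $\Delta$, we have $\nu^*\rho\ge c\,r^{2N}$ for some integer $N\ge1$, and $|\partial\log\nu^*\rho|\ge c/r$. Fix $0<a<1/N$. Then, on $\tilde Z\setminus\Delta$,
\begin{equation}\label{eq_blow}
\tr_{\tilde\omega}dd^c\rho^a\ge a\rho^a(c\,a\,r^{-2}-C)\longrightarrow+\infty\qquad\text{as }r\to0 .
\end{equation}
On $Y$, we use the identity
\[
dd^c(\rho+\eta)^a=a^2(\rho+\eta)^{a-1}dd^c\rho+a(1-a)(\rho+\eta)^a\,dd^c\log(\rho+\eta).
\]
Together with the convexity of the exponential, it gives, uniformly in $0<\eta\le1$,
\begin{equation}\label{eq_two}
dd^c(\rho+\eta)^a\ge-C\omega,\qquad dd^c(\rho+\eta)^a\ge a^2(\rho+\eta)^{a-1}dd^c\rho-C\omega .
\end{equation}

Let $P$ be the finite set of singular points of $\Gamma$. Take $\psi$ as in \eqref{eq_bump} with $K$ large, and put $f_{2,\eta}:=\psi+(\rho+\eta)^a$. By the first inequality in \eqref{eq_two}, $\theta_{f_{2,\eta}}$ is positive on a fixed neighborhood of $P$. At the other points of $\Gamma$, we have $\kappa_2(dd^c\rho)>0$, and we use the second inequality. In view of this and of \eqref{eq_blow}, there is $c_0>0$ such that
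\begin{align}
&\kappa_2(\theta_{f_{2,\eta}})>0&&\text{on }\{\rho\le c_0\},\text{ for all small }\eta>0,\label{eq_p1}\\
&\tr_{\tilde\omega}\theta_{f_{2,0}}>0&&\text{on }Z\cap\{0<\rho\le c_0\}.\label{eq_p2}
\end{align}

Choose $A$ so that $f_1+A>f_{2,1}+1$ on $Z\cap\{\rho\ge c_0\}$. Then choose $0<c_1<c_0/2$ so that $f_1+A<f_{2,0}-1$ on $Z\cap\{0<\rho\le2c_1\}$. We fix $\eta>0$ so small that \eqref{eq_p1} holds, and that \eqref{eq_p2} holds for $f_{2,\eta}$ on the compact set $Z\cap\{c_1\le\rho\le c_0\}$.

The function $\widetilde{\max}(f_1+A,f_{2,\eta})$ on $Z\setminus\Gamma$ equals $f_{2,\eta}$ where $\rho\le2c_1$. It therefore extends to a smooth function $f$ on $Y$ which equals $f_{2,\eta}$ on $\{\rho<c_1\}$. At the points of $Z$ where $\rho<c_1$, condition ii) follows from \eqref{eq_p1}. At the remaining points, $T_xZ$ has dimension two, and the restriction of $\theta_f$ to it has positive $\tilde\omega$-trace by \eqref{eq_max}. So ii) holds everywhere, and Lemma \ref{lem_glue} shows that $F$ is $1$-positive.
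\end{proof}

\section{Differential operators and Harder-Narasimhan potentials}\label{sect_lip}

This section contains the proof of Theorem \ref{thm_hn}a). We first recall what we need from \cite[\S2]{Fin}.

There is a negligible set $S\subset B$ with the following properties. For $b\notin S$, put $Y:=X_b$, $F:=L|_Y$ and $h:=h^L|_Y$. Let $\calF^k_\lambda\subset H^0(Y,F^{\otimes k})$ be the fiber at $b$ of the largest step of the Harder-Narasimhan filtration of $E_k$ whose slopes are all at least $\lambda$. Then, for a constant $C_0$ independent of $b$,
\begin{equation}\label{eq_filt}
\calF^k_\lambda\cdot\calF^l_\mu\subset\calF^{k+l}_{\lambda+\mu},\qquad
\calF^k_{-C_0k}=H^0(Y,F^{\otimes k}),\qquad
\calF^k_\lambda=0\ \text{ for }\lambda>C_0k .
\end{equation}
Let $e_i$ be an $L^2$-orthonormal basis of $H^0(Y,F^{\otimes k})$ adapted to this filtration, with weights $w_i$. For $t\ge0$, the geodesic ray of the filtration has as its potential the upper semicontinuous regularization of
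\begin{equation}\label{eq_ray}
\limsup_{k\to\infty}\frac1k\log\sum_ie^{tw_i}|e_i|_h^2 .
\end{equation}
On $Y$, the function $\HN(\omega_L)$ equals almost everywhere the derivative of this potential at $t=0$.

We will work with the functions
\begin{equation}
u_t(x):=\sup\Big\{\frac{\log|s(x)|_h^2+t\lambda}{k}\ :\ k\ge1,\ s\in\calF^k_\lambda,\ \sup_Y|s|_h\le1\Big\}.
\end{equation}
They are finite, convex in $t$, and satisfy $u_t\le C_0t$. By definition, any $s\in\calF^k_\lambda$ satisfies
\begin{equation}\label{eq_ext}
|s(x)|_h^2\le\sup_Y|s|_h^2\cdot\exp(ku_t(x)-t\lambda).
\end{equation}

By Tian's theorem \cite{Tian}, the normalized Bergman kernel of a smooth positive metric on $F$ tends uniformly to $1$. We use the following consequence: for any such metric $h'$, any $x\in Y$ and all large $m$, there is $\sigma\in H^0(Y,F^{\otimes m})$ with
\begin{equation}\label{eq_peak}
\sup_Y|\sigma|_{h'}\le1,\qquad|\sigma(x)|_{h'}\ge\tfrac12 .
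\end{equation}
In particular, $u_0=0$.

\begin{lem}\label{lem_ray}
The function \eqref{eq_ray} equals $u_t$.
\end{lem}

\begin{proof}
Both $\sup_Y|e_i|_h^2$ and the number of the $e_i$ grow at most polynomially in $k$. So \eqref{eq_ext} shows that \eqref{eq_ray} is at most $u_t$.

Conversely, let $s\in\calF^k_\lambda$ with $\sup_Y|s|_h\le1$. The section $s^l$ has bounded $L^2$-norm, and it is a combination of the basis elements of degree $kl$ with $w_i\ge l\lambda$. By the Cauchy-Schwarz inequality, $e^{tl\lambda}|s|_h^{2l}\le C\sum_ie^{tw_i}|e_i|_h^2$. It remains to let $l\to\infty$.
\end{proof}

We view sections of $L^{\otimes k}$ as functions of degree $k$ on the complement of the zero section in $L^*$. Let $\mathcal A$ be the vector bundle on $X$ whose sections are the $\mathbb C^*$-invariant vector fields on this space which are tangent to the fibers over $B$. Fix $k_0\ge1$ so large that $W:=\pi_*(\mathcal A\otimes L^{\otimes k_0})$ is locally free, commutes with base change, and generates $\mathcal A\otimes L^{\otimes k_0}$. An element $V\in W_b$ is a holomorphic vector field of degree $k_0$ over $X_b$.

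\begin{lem}\label{lem_diff}
There is $C_1\ge0$ such that $V(\calF^k_\lambda)\subset\calF^{k+k_0}_{\lambda-C_1}$ for all $b\notin S$, $V\in W_b$, $k\ge1$ and $\lambda\in\mathbb R$.
\end{lem}

\begin{proof}
The vector fields are tangent to the fibers, so differentiation defines an $\calO_B$-linear map $W\otimes E_k\to E_{k+k_0}$. Choose $C_1\ge0$ so that all the slopes of $W$ are at least $-C_1$.

On a compact K\"ahler manifold, the tensor product of two semistable sheaves is semistable modulo torsion, cf. \cite{BS}. Hence, if $\mathcal E\subset E_k$ has all its slopes at least $\lambda$, then $W\otimes\mathcal E$ has all its slopes at least $\lambda-C_1$. Such a sheaf has no non-zero map to a torsion-free sheaf whose slopes are all smaller than $\lambda-C_1$. The claim follows.
\end{proof}

\begin{prop}\label{prop_lip}
There are $C,t_0>0$, independent of $b\notin S$, such that
\[
|u_t(x)-u_t(y)|\le Ct\dist(x,y)\qquad\text{for all }x,y\in Y\text{ and }0\le t\le t_0 .
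\]
\end{prop}

\begin{proof}
The constants below are uniform in $b$ and in the points considered, because $X$ is compact. Let $p:F^*\to Y$ be the projection, and put $\rho(z):=\log|z|^2$ and $\Sigma:=\{\rho=0\}$. A section $s$ of $F^{\otimes k}$ satisfies $|s(z)|^2=|s(p(z))|_h^2\,e^{k\rho(z)}$.

Fix $x_0\in Y$ and $z_0\in\Sigma$ above it. Since $W$ generates $\mathcal A\otimes L^{\otimes k_0}$, there are uniformly bounded elements $V_\xi\in W_b$, depending affinely on $\xi\in T_{x_0}Y$, $|\xi|\le1$, such that
\[
dp(V_\xi(z_0))=\xi,\qquad\partial\rho(V_\xi(z_0))=1 .
\]
Let $\Phi^\xi_\zeta$ be the flow of $V_\xi$. On $\Sigma$, it is defined for all small $\zeta\in\mathbb C$. For small $\delta>0$, the map $\xi\mapsto p(\Phi^\xi_\delta(z_0))$ has the form $\delta\xi+O(\delta^2)$ in coordinates centered at $x_0$. By Brouwer's theorem, its image contains the closed ball of radius $\delta/3$ around $x_0$.

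We fix $\xi$, drop it from the notation, and put $x:=p(\Phi_\delta(z_0))$. We claim that
\begin{equation}\label{eq_claim}
u_t(x)\le u_t(x_0)+C(t\delta+\delta^2).
\end{equation}

As $V$ is homogeneous, $|\partial\rho(V)|$ is constant on the circles of $\Sigma$. So $v:=\frac12(1+|\partial\rho(V)|^2)$ is a smooth positive function on $Y$, with $v\ge|\partial\rho(V)|$ and $v(x_0)=1$. For $z\in\Sigma$, Taylor's formula gives
\begin{equation}\label{eq_flow}
\rho(\Phi_\zeta(z))\le2|\zeta|\,v(p(z))+C|\zeta|^2,\qquad\rho(\Phi_\delta(z_0))\ge2\delta-C\delta^2 .
\end{equation}

Let $s\in\calF^k_\lambda$ with $\sup_Y|s|_h\le1$, where $k$ is large. On $\Sigma$, we have $s\circ\Phi_\delta=\sum_{j\ge0}G_j$, where by Lemma \ref{lem_diff},
\[
G_j:=\frac{\delta^j}{j!}V^js\in\calF^{k+jk_0}_{\lambda-jC_1}.
\]
Cauchy's estimate on the circle $|\zeta|=r$ and \eqref{eq_flow} yield
\begin{equation}\label{eq_cauchy}
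|G_j|_h\le(\delta/r)^j\exp\big(k(rv+Cr^2)\big).
\end{equation}

We compensate for the term $rv$ by a peak section. Fix a uniform constant $M\ge1$ for which the metric $he^{2v/M}$ is positive, and put $m:=\lceil M\delta k\rceil$. By \eqref{eq_peak}, there is $\sigma\in H^0(Y,F^{\otimes m})$ with
\begin{equation}\label{eq_sigma}
|\sigma|_h\le e^{-\delta kv},\qquad|\sigma(x_0)|_h\ge\tfrac12e^{-\delta k-1}.
\end{equation}
Taking $r=\delta$ and $r=e\delta$ in \eqref{eq_cauchy}, we find a constant $C_2$ with
\[
\sup_Y|G_j\sigma|_h\le\min\big(e^{C_2k\delta^2},\,e^{C_2k\delta-j}\big).
\]
By \eqref{eq_filt}, the section $G_j\sigma$ lies in $\calF^{k+jk_0+m}_{\lambda-jC_1-mC_0}$. So \eqref{eq_ext} and the bound $u_t\le C_0t$ give a constant $C_3>0$ with
\[
|G_j\sigma(x_0)|_h\le\sup_Y|G_j\sigma|_h\cdot\exp\Big(\frac{ku_t(x_0)-t\lambda}2+C_3t(j+m)\Big).
\]

Let $t\le t_0:=1/(2C_3)$. We sum over $j$, using the first bound on $\sup_Y|G_j\sigma|_h$ when $j\le2C_2k\delta$ and the second one otherwise. This gives
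\[
|s(\Phi_\delta(z_0))|\cdot|\sigma(x_0)|_h\le Ck\exp\Big(\frac{ku_t(x_0)-t\lambda}2+Ck(t\delta+\delta^2)\Big).
\]
By \eqref{eq_flow} and \eqref{eq_sigma}, the left-hand side is at least $\frac1{2e}|s(x)|_he^{-Ck\delta^2}$. Therefore
\[
\frac{\log|s(x)|_h^2+t\lambda}k\le u_t(x_0)+C(t\delta+\delta^2)+O\Big(\frac{\log k}k\Big).
\]
Replacing $s$ by its powers removes the last term, as well as the assumption that $k$ is large. Taking the supremum over $s$, we obtain \eqref{eq_claim}.

We have shown that $|u_t(x)-u_t(y)|\le C(t\dist(x,y)+\dist(x,y)^2)$ for nearby points $x,y$. For arbitrary points, we divide a minimizing geodesic between them into $N$ equal parts, add up these inequalities, and let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_hn}a)]
By Proposition \ref{prop_lip}, $u_t$ is continuous for $t\le t_0$. By Lemma \ref{lem_ray}, it is then the potential of the geodesic ray. Its derivative at $t=0$ is the pointwise limit of the $C$-Lipschitz functions $u_t/t$, and so it is $C$-Lipschitz.
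\end{proof}

\section{A Harder-Narasimhan filtration which is not finitely generated}\label{sect_fg}

In this last section, we construct the example of Theorem \ref{thm_hn}b). Recall that the filtration is \emph{finitely generated} if there is $k_1$ such that each $\calF^k_\lambda$ is spanned by products of sections of degrees at most $k_1$ whose weights add up to at least $\lambda$. In this case, $\sup_k\mu_{\max}(E_k)/k$ is attained for some $k\le k_1$. We will make this supremum irrational.

Let $B$ be an elliptic curve, with $\int_B\omega_B=1$, and let $\calO(o)$ be the line bundle of its origin. Let $p_1,p_2:B\times B\to B$ be the projections, and let $\mathcal P$ be the Poincar\'e bundle. For integers $a,l,c$ with $c>0$, put
\[
N(a,l,c):=p_1^*\calO(o)^{\otimes a}\otimes\mathcal P^{\otimes l}\otimes p_2^*\calO(o)^{\otimes c}.
\]
By the Riemann-Roch theorem, the vector bundle $p_{1*}N(a,l,c)$ has rank $c$ and degree $ac-l^2$. Since $c\ne0$, every translation of the base lifts to a translation of $B\times B$ which preserves $N(a,l,c)$ up to a pull-back from the base. So this direct image is semi-homogeneous, and hence semistable \cite{Muk}.

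\begin{proof}[Proof of Theorem \ref{thm_hn}b)]
Let $N_0:=N(0,2,1)$ and $N_1:=N(-2,2,2)$. We put $X:=\mathbb P((N_0\oplus N_1)^*)$ and $L:=\calO(1)$, and we map $X$ to $B$ through $p_1$. This map is a submersion. The bundle $L$ is relatively ample, because $N_0$ and $N_1$ have positive degree on the fibers of $p_1$. We have
\[
E_k=\bigoplus_{j=0}^kp_{1*}N(-2j,2k,k+j).
\]
The $j$-th summand is semistable of slope $kf(j/k)$, where $f(s):=-2s-4/(1+s)$. Hence $\mu_{\max}(E_k)/k=\max_jf(j/k)$, which is a rational number.

On $[0,1]$, the function $f$ attains its maximum at $s=\sqrt2-1$. So $\sup_k\mu_{\max}(E_k)/k=2-4\sqrt2$, and this supremum is not attained. Over a curve, the Harder-Narasimhan filtration consists of subbundles, so the argument applies to every fiber.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AG} A. Andreotti and H. Grauert. Th\'eor\`emes de finitude pour la cohomologie des espaces complexes. \emph{Bull. Soc. Math. France}, 90:193--259, 1962.
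\bibitem{BS} S. Bando and Y.-T. Siu. Stable sheaves and Einstein-Hermitian metrics. In \emph{Geometry and analysis on complex manifolds}, 39--50. World Scientific, 1994.
\bibitem{Ber} R. Berman. From Monge-Amp\`ere equations to envelopes and geodesic rays in the zero temperature limit. \emph{Math. Z.}, 291:365--394, 2019.
\bibitem{Bou02} S. Boucksom. On the volume of a line bundle. \emph{Internat. J. Math.}, 13:1043--1063, 2002.
\bibitem{Bou04} S. Boucksom. Divisorial Zariski decompositions on compact complex manifolds. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 37:45--76, 2004.
\bibitem{ChenVol} H. Chen. Computing the volume function on a projective bundle over a curve. \emph{RIMS K\^oky\^uroku}, 1745:169--182, 2011.
\bibitem{Che} P. Cherrier. \'Equations de Monge-Amp\`ere sur les vari\'et\'es hermitiennes compactes. \emph{Bull. Sci. Math.}, 111:343--385, 1987.
\bibitem{CTW} J. Chu, V. Tosatti and B. Weinkove. $C^{1,1}$ regularity for degenerate complex Monge-Amp\`ere equations and geodesic rays. \emph{Comm. Partial Differential Equations}, 43:292--312, 2018.
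\bibitem{Cut} S. D. Cutkosky. Zariski decomposition of divisors on algebraic varieties. \emph{Duke Math. J.}, 53:149--156, 1986.
\bibitem{DW} G. Daskalopoulos and R. Wentworth. Convergence properties of the Yang-Mills flow on K\"ahler surfaces. \emph{J. Reine Angew. Math.}, 575:69--99, 2004.
\bibitem{Dem85} J.-P. Demailly. Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie. \emph{Ann. Inst. Fourier}, 35:189--229, 1985.
\bibitem{Dem92} J.-P. Demailly. Regularization of closed positive currents and intersection theory. \emph{J. Algebraic Geom.}, 1:361--409, 1992.
\bibitem{Dem10} J.-P. Demailly. Holomorphic Morse inequalities and asymptotic cohomology groups: a tribute to Bernhard Riemann. \emph{Milan J. Math.}, 78:265--277, 2010.
\bibitem{Dem11} J.-P. Demailly. A converse to the Andreotti-Grauert theorem. \emph{Ann. Fac. Sci. Toulouse Math.}, 20:123--135, 2011. arXiv:1011.3635.
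\bibitem{DNT} E. Di Nezza and S. Trapani. Monge-Amp\`ere measures on contact sets. \emph{Math. Res. Lett.}, 28:1337--1352, 2021.
\bibitem{DX} Y.-H. Du and S.-Y. Xie. Ample vector bundles without Griffiths-semipositive metrics. arXiv:2609.26504, 2026.
\bibitem{EKL} L. Ein, O. K\"uchle and R. Lazarsfeld. Local positivity of ample line bundles. \emph{J. Differential Geom.}, 42:193--219, 1995.
\bibitem{Fin} S. Finski. About Wess-Zumino-Witten equation and Harder-Narasimhan potentials. arXiv preprint, 2024.
\bibitem{Gau} P. Gauduchon. Le th\'eor\`eme de l'excentricit\'e nulle. \emph{C. R. Acad. Sci. Paris}, 285:387--390, 1977.
\bibitem{LZZ} C. Li, C. Zhang and X. Zhang. Mean curvature positivity and rational connectedness. arXiv preprint, 2021.
\bibitem{LW} K. Liu and X. Wan. Stable ample vector bundles without semipositive Kobayashi curvature. arXiv:2609.37309, 2026.
\bibitem{Mat} S. Matsumura. Asymptotic cohomology vanishing and a converse to the Andreotti-Grauert theorem on surfaces. \emph{Ann. Inst. Fourier}, 63:2199--2221, 2013.
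\bibitem{Muk} S. Mukai. Semi-homogeneous vector bundles on an abelian variety. \emph{J. Math. Kyoto Univ.}, 18:239--272, 1978.
\bibitem{Pop} D. Popovici. Regularization of currents with mass control and singular Morse inequalities. \emph{J. Differential Geom.}, 80:281--326, 2008.
\bibitem{Tian} G. Tian. On a set of polarized K\"ahler metrics on algebraic manifolds. \emph{J. Differential Geom.}, 32:99--130, 1990.
\bibitem{Tot} B. Totaro. Line bundles with partially vanishing cohomology. \emph{J. Eur. Math. Soc.}, 15:731--754, 2013.
\end{thebibliography}

\end{document}
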